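\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{protocol}{Protocol}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bk}{\operatorname{bk}}

\title{Nearly Complete Ruzsa--Szemer\'edi Graphs\\ from Multi-Scale NOF Protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A matching in a graph is \emph{induced} if its vertices span no other edge. Fox and Loh, and Alon, Moitra and Sudakov, found dense, and even nearly complete, graphs on $n$ vertices that split into $n^{1+O(1/\log\log n)}$ induced matchings. We reduce the number of matchings to $n\cdot 2^{(\log n)^{4/5+o(1)}}$. This gives the bound $2^{(\log n)^{4/5+o(1)}}$ for the book problem of Erd\H{o}s and Rothschild, in place of $n^{O(1/\log\log n)}$. The graphs come from a set $V\subseteq[N]$ of density $2^{-(\log N)^{4/5+o(1)}}$ such that almost all of $V\times V$ is corner-free. For such sets only the exponent $4/5$ can be improved.

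The construction is a protocol for addition in the Number On the Forehead (NOF) model which repeats one geometric test at many scales. It shows that three players can check $x+y=z$ with $\log\log N+2$ bits, provided that $z$ comes with a checksum of $(\log N)^{4/5+o(1)}$ bits. The complexity of addition without a checksum remains open.
\end{abstract}

\section{Introduction}

Ruzsa and Szemer\'edi \cite{RS} proved that an $n$-vertex graph whose edges split into $n$ induced matchings has $o(n^2)$ edges. Using the progression-free sets of Behrend \cite{Beh}, they also showed that such a graph can have\footnote{We write $\log$ for the base $2$ logarithm and $\|\cdot\|$ for the Euclidean norm.} $n^2 2^{-O(\sqrt{\log n})}$ edges.

The arithmetic counterpart is the corners theorem of Ajtai and Szemer\'edi \cite{AjS}. A \emph{corner} is a triple $(x,y),(x+\delta,y),(x,y+\delta)$ with $\delta\ne0$. Behrend's sets yield corner-free subsets of $[N]\times[N]$ of density $2^{-O(\sqrt{\log N})}$, and the implied constant was lowered by Linial and Shraibman \cite{LS} and then by Green \cite{Gre}. In the other direction, Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS} proved that a corner-free subset of $[N]\times[N]$ has density at most
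\begin{equation}\label{jllos}
2^{-\Omega((\log N)^{1/600})}.
\end{equation}

All these graphs and sets are sparse. In several problems the graph has to be dense, and the question is how many matchings are then needed. One of them is due to Erd\H{o}s and Rothschild (see \cite{Erd}). Consider the $n$-vertex graphs with at least $cn^2$ edges in which every edge lies in a triangle. Let $\bk(n,c)$ be the largest $b$ such that each of them has an edge that lies in at least $b$ triangles. For fixed $c<1/4$, the triangle removal lemma gives $\bk(n,c)\to\infty$, and Erd\H{o}s asked whether the growth is polynomial. Fox and Loh \cite{FL} showed that it is not. Alon, Moitra and Sudakov \cite{AMS} then built graphs with $(1-o(1))\binom n2$ edges that split into few induced matchings. The bound on $\bk(n,c)$ and the number of matchings per vertex are both
\begin{equation}\label{old}
n^{O(1/\log\log n)}.
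\end{equation}
We know of no later improvement. The loss \eqref{old} is the one in the progression-free sets of Salem and Spencer \cite{SS}, which preceded Behrend's. The purpose of this paper is to obtain a bound of Behrend's type in the dense setting.

For $N\ge4$ and $0<\eps\le1/2$ put
\[
\Gamma(N,\eps)=(\log N)^{4/5}\Big(\log\frac{\log N}{\eps}\Big)^{1/5}.
\]

\begin{theorem}\label{thm:corner}
There is an absolute constant $C$ such that for all $N\ge4$ and $0<\eps\le1/2$ there are a set $V\subseteq[N]$ and a symmetric corner-free set $A\subseteq V\times V$ with
\[
|V|\ge N\cdot2^{-C\,\Gamma(N,\eps)}\qquad\text{and}\qquad |A|\ge(1-\eps)|V|^2 .
\]
In fact, $V$ and $A$ have the stronger property
\begin{equation}\tag{$*$}\label{star}
(x,y)\in A,\quad (x,y+\delta)\in A,\quad x+\delta\in V\qquad\Longrightarrow\qquad\delta=0 .
\end{equation}
\end{theorem}

By \eqref{jllos}, any such $V$ has density $2^{-\Omega((\log N)^{1/600})}$ or less. So for fixed $\eps$ the theorem is optimal up to the power of $\log N$.

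\begin{theorem}\label{thm:rs}
For all $n\ge4$ and $0<\eps\le1/2$ there is an $n$-vertex graph with at least $(1-\eps)\binom n2$ edges whose edge set splits into at most $n\cdot2^{O(\Gamma(n,\eps))}$ induced matchings.
\end{theorem}

\begin{corollary}\label{cor:book}
For every fixed $c<1/4$,
\[
\bk(n,c)\le 2^{O\left((\log n)^{4/5}(\log\log n)^{1/5}\right)}.
\]
\end{corollary}

Theorem \ref{thm:rs} also improves the case where polynomially few edges are missing. For fixed small $\gamma>0$ and large $n$, it gives $n^{1+\gamma}$ induced matchings with only $n^{2-\Omega(\gamma^5)}$ non-edges. The saving in the exponent obtained in \cite{AMS} is exponentially small in $1/\gamma$. A polynomial dependence is the best possible, since one of the matchings has $\Omega(n^{1-\gamma})$ edges and therefore spans $\Omega(n^{2-2\gamma})$ non-edges.

\subsection{The Computational Perspective}

In the NOF model of Chandra, Furst and Lipton \cite{CFL}, three players $P_x,P_y,P_z$ hold inputs $x,y,z$ on their foreheads, so that each sees only the other two. They communicate on a blackboard in order to decide whether $f(x,y)=z$, for a known function $f$ on $[N]\times[N]$. In a \emph{one-round} protocol $P_z$ posts a message. Each of the others then posts one bit, determined by that message and the inputs he sees, and the input is accepted if both bits are $1$. The following connection is well known \cite{CFL,AS}.

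\begin{claim}\label{claim:nof}
Let $f$ be injective in each variable, and fix a one-round protocol for $f$. Let $G_i\subseteq K_{N,N}$ consist of the pairs $(x,y)$ on which $P_z$ posts the message $i$. Then the edges of $G_i$ with a given value of $f$ form an induced matching of $G_i$.
\end{claim}

Indeed, let $(x,y')$, $(x',y)$ and $(x,y)$ be edges of $G_i$, where the first two have value $z$. On input $(x,y,z)$, each of $P_x$ and $P_y$ has the same view as on some accepted input. Hence $f(x,y)=z$, and the three edges coincide.

The case $f(x,y)=x+y$ is the exactly-$N$ problem. Linial and Shraibman \cite{LS} conjectured that its complexity is $o(\sqrt{\log N})$, and raised the possibility that it is $(\log\log N)^{O(1)}$. This last possibility is excluded by \eqref{jllos}. We consider \emph{addition with a checksum}:
\[
f(x,y)=\big(x+y,\ h(x,y)\big),
\]
where the designers of the protocol choose $h$. The checksum sits on the forehead of $P_z$ together with the claimed sum, and it too may be wrong. There are three reasons to study this variant.

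\begin{itemize}
\item It separates the two parameters in Claim \ref{claim:nof}. The communication controls the density of the graphs, and the checksum controls the number of matchings.

\item It is special to three players. With four players, a transcript can be placed on the fourth forehead and checked by the other three at constant cost. With three players, $P_z$ has to take part in the verification without seeing the checksum.

\item By Claim \ref{claim:nof}, pairs with the same message and the same checksum form a corner-free set. So by \eqref{jllos}, the message and the checksum have total length $(\log N)^{\Omega(1)}$. It is natural to ask whether nearly all of this length can go into the checksum.
\end{itemize}

Alon and Shraibman \cite{AS} recast the construction behind \eqref{old} as a protocol. That approach leads to checksums of about $\log N/\log\log N$ bits. We prove the following.

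\begin{theorem}\label{thm:protocol}
For $N\ge4$ and every integer $1\le b\le\log\log N$, there is a checksum of
\[
O\Big(2^{-b/5}\log N+(\log N)^{4/5}(\log\log N)^{1/5}\Big)
\]
bits for which addition with this checksum has a one-round protocol of cost $b+2$.
\end{theorem}

In particular, for fixed $\gamma>0$ and large $N$, the graph $K_{N,N}$ splits into $O(\gamma^{-5})$ graphs, each a union of $N^{1+\gamma}$ induced matchings. Such decompositions are the schedules for the shared channels of Birk, Linial and Meshulam \cite{BLM}; see \cite{AMS}.

\section{Proof of the Theorems}

We first work with vectors in $\R^d$. Write $\delta=z-x-y$. Player $P_z$ knows $x$ and $y$, player $P_y$ knows $x$ and $y+\delta=z-x$, and player $P_x$ knows $y$ and $x+\delta=z-y$. The basic test has two parameters $\rho$ and $\tau$, and is meant for inputs with $\big|\|x\|^2-\rho\big|\le\tau$.

\bigskip
\noindent\fbox{\begin{minipage}{0.96\linewidth}
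\begin{protocol}\label{prot:one}\textsf{An approximate test at one scale}
\begin{enumerate}
\item $P_z$ posts $1$ if and only if $|\ip{x}{y}|\le\tau$.
\item $P_y$ posts $1$ if and only if $|\ip{x}{y+\delta}|\le\tau$.
\item $P_x$ posts $1$ if and only if $\big|\|x+\delta\|^2-\rho\big|\le\tau$.
\end{enumerate}
\end{protocol}
\end{minipage}}
\bigskip

If all three bits are $1$, then $\delta$ is short:

\begin{claim}\label{claim:one}
Let $u,v,\delta\in\R^d$. Suppose that $\|u\|^2$ and $\|u+\delta\|^2$ differ by at most $2\tau$, and that $|\ip uv|\le\tau$ and $|\ip{u}{v+\delta}|\le\tau$. Then $\|\delta\|^2\le6\tau$.
\end{claim}

\begin{proof}
We have $\|\delta\|^2=\big(\|u+\delta\|^2-\|u\|^2\big)-2\ip{u}{v+\delta}+2\ip uv$.
\end{proof}

This test is not new. The idea of \cite{FL,AMS} is that in high dimension a small $\tau$ already accepts most pairs $x,y$. The asymmetric form of the test is the one in Beker's construction \cite{Bek} of sets with no skew corners, and \eqref{star} is a condition of that kind.

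Here is why the test alone gives only \eqref{old}. For inputs of length about $R$, we need $\tau$ to be at least about $R^2/\sqrt d$. So the test shrinks the possible error by a factor of only about $d^{1/4}$, and it can handle only a cube of side polynomial in $d$. Meanwhile $x+y$ ranges over a set that is $2^d$ times larger than the cube.

Our approach is to run the test again. Once $\|\delta\|\le r$ is known, we group the inputs into clusters of radius $\kappa r$ with gaps wider than $r$ between them. The players then agree on the clusters of $x$ and $y$ without communicating. They replace $x$ and $y$ by their offsets from the cluster centers, and these offsets are short and again nearly orthogonal. If $\kappa$ is somewhat smaller than $d^{1/4}$, the test halves the error. The gaps cost only a factor of about $e^{-d/\kappa}$ in the density of the inputs, and the sumset does not grow. Thus about $\kappa$ scales together cost no more than the factor $2^d$ paid at the start. The clusters are random, as in the padded decompositions of \cite{LSa,CKR}.

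\begin{proposition}\label{prop:cube}
There is an absolute constant $C_0$ with the following property. Let $0<\eps\le1/2$, and let $L,M,d$ be positive integers with
\[
M\le2^L\qquad\text{and}\qquad d\ge C_0L^4\log(2L/\eps).
\]
Put $Q=\{-M,\dots,M\}^d$. Then there are $V\subseteq Q$ and a symmetric $A\subseteq V\times V$ that satisfy \eqref{star}, with $|V|\ge2^{-d}|Q|$ and $|A|\ge(1-\eps)|V|^2$.
\end{proposition}

\begin{proof}
Set
\[
\kappa=400L,\qquad r_j=2^{-j}\,\frac{M\sqrt d}{4\kappa},\qquad R_j=\kappa r_j,\qquad \tau_j=\frac{r_j^2}{24},\qquad
\eta=2\exp\Big(-\frac{d}{3\cdot10^5\kappa^4}\Big).
\]
Note that $6\tau_j=r_{j+1}^2$. We take $C_0$ large enough that
\begin{equation}\label{large}
8(L+2)\eta\le\eps,\qquad d\ge24\kappa^2,\qquad d\ge1000(2L+1).
\end{equation}

\medskip\noindent\emph{The construction.}
Let $\rho=dM(M+1)/3$, which is the average of $\|x\|^2$ over $Q$. For $1\le j\le L$, let $\Pi_j$ be a Poisson process in $\R^d$ in which a ball of radius $R_j+r_j$ contains one point on average. Let $K$ be the number of $v\in\Z^d$ with $\|v\|\le r_{L+1}$, and mark each point of $\Z^d$ with probability $1/K$. All these random choices are independent.

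The set $V$ consists of the points $x\in Q$ that pass three tests.
\begin{enumerate}
\item[(a)] $\big|\|x\|^2-\rho\big|\le\tau_0$.
\item[(b)] For every $1\le j\le L$, exactly one point $c_j(x)\in\Pi_j$ is within distance $R_j+r_j$ of $x$, and
\[
R_j^2-2\tau_j\le\|x-c_j(x)\|^2\le R_j^2 .
\]
\item[(c)] The point $x$ is marked, and no other marked point is within distance $r_{L+1}$ of $x$.
\end{enumerate}
For $x\in V$, define the offsets $\xi_0(x)=x$ and $\xi_j(x)=x-c_j(x)$ for $1\le j\le L$. Let
\[
A=\big\{(x,y)\in V\times V:\ |\ip{\xi_j(x)}{\xi_j(y)}|\le\tau_j\ \text{ for all }0\le j\le L\big\}.
\]
This set is symmetric.

\medskip\noindent\emph{Property \eqref{star} holds for every outcome.}
Let $1\le j\le L$, and let $x,x'\in V$ satisfy $\|x-x'\|\le r_j$. Then $c_j(x')$ is within distance $R_j+r_j$ of $x$, so it equals $c_j(x)$ by (b). Hence
\begin{equation}\label{same}
\xi_j(x')-\xi_j(x)=x'-x .
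\end{equation}
For $j=0$, this identity holds for all $x,x'\in V$.

Now suppose that $(x,y),(x,y+\delta)\in A$ and $x+\delta\in V$. We show by induction on $j=0,\dots,L$ that $\|\delta\|\le r_{j+1}$. Put $u=\xi_j(x)$ and $v=\xi_j(y)$. Either $j=0$ or we already know that $\|\delta\|\le r_j$, so \eqref{same} gives
\[
\xi_j(x+\delta)=u+\delta,\qquad \xi_j(y+\delta)=v+\delta .
\]
By (a) or (b), the numbers $\|u\|^2$ and $\|u+\delta\|^2$ differ by at most $2\tau_j$. By the definition of $A$, both $|\ip uv|$ and $|\ip{u}{v+\delta}|$ are at most $\tau_j$. Claim \ref{claim:one} gives $\|\delta\|^2\le6\tau_j=r_{j+1}^2$, which completes the induction.

Thus $x$ and $x+\delta$ are points of $V$ at distance at most $r_{L+1}$, and (c) forces $\delta=0$.

\medskip\noindent\emph{The probability of passing \textup{(b)} and \textup{(c)}.}
This probability is the same for all lattice points; call it $p$. A ball of radius $R_j+r_j$ contains exactly one point of $\Pi_j$ with probability $e^{-1}$, and that point is then uniform in the ball. Since $2\tau_j/R_j^2=1/(12\kappa^2)$, condition (b) holds for a given $j$ with probability
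\[
e^{-1}\Big(\frac{\kappa}{\kappa+1}\Big)^d\bigg(1-\Big(1-\frac1{12\kappa^2}\Big)^{d/2}\bigg)\ \ge\ e^{-2-d/\kappa},
\]
where we used $d\ge24\kappa^2$.

Next, $M\le2^L$ gives $r_{L+1}^2\le d/(64\kappa^2)\le10^{-7}d$. Therefore
\[
K\le e^{10r_{L+1}^2}\sum_{v\in\Z^d}e^{-10\|v\|^2}\le e^{10^{-6}d}\,(1+3e^{-10})^d\le e^{d/1000}.
\]
Test (c) is passed with probability $K^{-1}(1-1/K)^{K-1}\ge1/(eK)$. Using \eqref{large}, we obtain
\begin{equation}\label{p}
p\ge\exp\Big(-2L-\frac d{400}-1-\frac d{1000}\Big)\ge e^{-d/200}.
\end{equation}

\medskip\noindent\emph{Three estimates in the cube.}
Consider a sum of $d$ independent variables, each confined to an interval of length $\ell$. By Hoeffding's inequality, it deviates from its mean by $s$ or more in a given direction with probability at most $\exp(-2s^2/(d\ell^2))$. Let $x,y$ be independent and uniform in $Q$. Since $\tau_0=dM^2/(384\kappa^2)$, taking $\ell=M^2$ and $\ell=2M^2$ gives
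\begin{equation}\label{cube}
\Pr\big[\,\big|\|x\|^2-\rho\big|>\tau_0\big]\le\eta,\qquad \Pr\big[\,|\ip xy|>\tau_0\big]\le\eta .
\end{equation}
Call the pair $(x,y)$ \emph{near} if $\|x-y\|\le M\sqrt d/2$, and \emph{far} otherwise. The mean of $\|x-y\|^2$ is at least $2dM^2/3$. Taking $\ell=4M^2$ and $s=5dM^2/12$ gives
\begin{equation}\label{near}
\Pr[(x,y)\text{ is near}]\le e^{-d/50}.
\end{equation}

\medskip\noindent\emph{Most pairs belong to $A$.}
Let $B=|V|^2-|A|$. We bound $\E B$, where the expectation is over the Poisson processes and the marks.

A near pair lies in $V\times V$ with probability at most $p$. By \eqref{p} and \eqref{near}, the near pairs contribute at most
\[
p\,e^{-d/50}|Q|^2\le e^{-3d/200}p^2|Q|^2\le\eta\,p^2|Q|^2 .
\]

Tests (b) and (c) for $x$ depend only on the random choices within distance $R_1+r_1\le M\sqrt d/4$ of $x$. So for a far pair, the two points pass these tests independently, and both pass with probability $p^2$. By \eqref{cube}, the far pairs with $|\ip xy|>\tau_0$ contribute at most $\eta p^2|Q|^2$.

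Finally, fix a far pair and condition on both points passing (b) and (c). For $1\le j\le L$, the offsets $\xi_j(x)$ and $\xi_j(y)$ are then independent, have rotation-invariant distributions, and have length at most $R_j$. If $w$ is uniform on the unit sphere of $\R^d$, then $\Pr[|w_1|>t]\le2e^{-dt^2/2}$ \cite[Lemma 2.2]{Ball}. With $t=\tau_j/R_j^2=1/(24\kappa^2)$, this gives
\[
\Pr\big[\,|\ip{\xi_j(x)}{\xi_j(y)}|>\tau_j\big]\le2e^{-d/(1152\kappa^4)}\le\eta .
\]
These $L$ events contribute at most $L\eta p^2|Q|^2$.

Altogether, $\E B\le(L+2)\eta p^2|Q|^2$. By \eqref{cube}, at least half of $Q$ passes (a), so $\E|V|\ge p|Q|/2$. Hence, by \eqref{large},
\[
\E\Big[|V|^2-\frac B\eps\Big]\ \ge\ \frac{p^2|Q|^2}4-\frac{p^2|Q|^2}8\ =\ \frac{p^2|Q|^2}8 .
\]
Fix an outcome in which $|V|^2-B/\eps\ge p^2|Q|^2/8$. Then $B\le\eps|V|^2$, and $|V|\ge p|Q|/3\ge2^{-d}|Q|$.
\end{proof}

It remains to choose the parameters and pass to the integers.

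\begin{proof}[Proof of Theorem \ref{thm:corner}]
Property \eqref{star} implies that $A$ is corner-free, so it suffices to prove \eqref{star}. The \emph{trivial choice} $V=\{1\}$, $A=\{(1,1)\}$ satisfies it.

Let $\lambda=\log((\log N)/\eps)$, so that $\lambda\ge2$. If $\lambda\ge\log N$, then $\Gamma(N,\eps)\ge\log N$ and the trivial choice works. Otherwise, set
\[
L=\Big\lceil\Big(\frac{\log N}{\lambda}\Big)^{1/5}\Big\rceil,\qquad d=\big\lceil2C_0L^4\lambda\big\rceil .
\]
Then $d=O(\Gamma(N,\eps))$ and $dL\ge\log N$. Also $L\le2\log N$, so $\log(2L/\eps)\le\lambda+2\le2\lambda$. We shall find $V$ with $|V|\ge6^{-d}N$.

If $N\le5^d$, the trivial choice works again. Otherwise, let $M\ge1$ be the largest integer with $(4M+1)^d\le N$. Then $M\le N^{1/d}\le2^L$, so Proposition \ref{prop:cube} applies. Since $N<(4M+5)^d\le3^d|Q|$, it gives $|V|\ge6^{-d}N$. Now map $Q$ into $[N]$ by
\[
\varphi(x)=1+\sum_{i=1}^d(x_i+M)(4M+1)^{i-1}.
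\]
Adding two of these expansions produces no carry. So $\varphi(x)+\varphi(y')=\varphi(x')+\varphi(y)$ holds exactly when $x+y'=x'+y$. Thus $\varphi$ is injective and preserves \eqref{star}.
\end{proof}

In the language of communication, we have obtained the following protocol.

\bigskip
\noindent\fbox{\begin{minipage}{0.96\linewidth}
\begin{protocol}\label{prot:many}\textsf{Addition at all scales, for typical pairs $x,y\in V$}
\begin{enumerate}
\item $P_z$ posts $1$ if and only if $(x,y)\in A$.
\item $P_y$ posts $1$ if and only if $(x,z-x)\in A$.
\item $P_x$ posts $1$ if and only if $z-y\in V$.
\end{enumerate}
\end{protocol}
\end{minipage}}
\bigskip

By \eqref{star}, all three bits are $1$ exactly when $(x,y)\in A$ and $z=x+y$. To handle all inputs we use random translations, as in \cite{CFL,LS}. The difference is that the index of a translation goes into the checksum and is not posted.

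\begin{proposition}\label{prop:all}
Let $N\ge4$ and $k=2^b\le\log N$. Let $V\subseteq[N]$ be nonempty, and let $A\subseteq V\times V$ satisfy \eqref{star} and $|A|\ge(1-N^{-3/k})|V|^2$. Then there is a checksum of $2\log(N/|V|)+O(\log\log N)$ bits with a one-round protocol of cost $b+2$.
\end{proposition}

\begin{proof}
For each $i\in[k]$, choose two infinite sequences $(s_{i,m})_{m\ge1}$ and $(t_{i,m})_{m\ge1}$. All their terms are independent and uniform in $\{-N,\dots,N\}$. For $x\in[N]$, let $\alpha_i(x)$ be the least $m$ with $x-s_{i,m}\in V$, and put $x_i=x-s_{i,\alpha_i(x)}$. For $y\in[N]$, define $\beta_i(y)$ and $y_i$ in the same way from the second sequence.

For fixed $x,y$, the $k$ pairs $(x_i,y_i)$ are independent and uniform in $V\times V$. They all lie outside $A$ with probability at most $N^{-3}$. So with probability at least $3/4$, every pair $(x,y)$ has an index $i$ with $(x_i,y_i)\in A$.

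Let $m_0=\lceil(3N/|V|)\ln(8kN)\rceil$. Each of the $2kN$ numbers $\alpha_i(x),\beta_i(y)$ exceeds $m_0$ with probability at most $(1-|V|/(3N))^{m_0}\le1/(8kN)$. So with probability at least $3/4$, none of them does.

Fix sequences with both properties. Let $i(x,y)$ be the least $i$ with $(x_i,y_i)\in A$, and for this $i$ define
\[
h(x,y)=\big(\alpha_i(x),\beta_i(y)\big).
\]
This takes $2\lceil\log m_0\rceil$ bits.

Suppose that the forehead of $P_z$ shows $(z,w)$. Put $x'=z-y$ and $y'=z-x$. Player $P_z$ posts $i=i(x,y)$. Player $P_y$ posts $1$ if $y'\in[N]$, $i(x,y')=i$ and $h(x,y')=w$. Player $P_x$ posts $1$ if $x'\in[N]$, $i(x',y)=i$ and $h(x',y)=w$. Correct inputs are clearly accepted.

Conversely, suppose that both bits are $1$. Comparing the two expressions for $w$ gives $\alpha_i(x')=\alpha_i(x)$ and $\beta_i(y')=\beta_i(y)$. With $\delta=z-x-y$, it follows that $x'_i=x_i+\delta$ and $y'_i=y_i+\delta$. Now $(x_i,y_i)\in A$, $(x_i,y'_i)\in A$ and $x'_i\in V$, so $\delta=0$ by \eqref{star}. Thus $z=x+y$ and $w=h(x,y)$.
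\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:protocol}]
Apply Theorem \ref{thm:corner} with $\eps=N^{-3/k}\le1/2$, where $k=2^b$, and then apply Proposition \ref{prop:all}. The length of the checksum is as claimed, because
\[
\Gamma(N,\eps)\le(\log N)^{4/5}\Big((\log\log N)^{1/5}+(3\cdot2^{-b}\log N)^{1/5}\Big).\qedhere
\]
\end{proof}

We end with the two statements about graphs.

\begin{proof}[Proof of Theorem \ref{thm:rs}]
Let $N=\lceil n\,2^{2C\Gamma(n,\eps/2)}\rceil$. It suffices to use at most $2N$ matchings. If $N>n^2$, take $K_n$ and let each edge be its own matching. Otherwise $\Gamma(N,\eps/2)\le2\Gamma(n,\eps/2)$, so Theorem \ref{thm:corner} with parameter $\eps/2$ gives $V\subseteq[N]$ with $|V|\ge n$.

Join distinct $x,y\in V$ when $(x,y)\in A$. At most an $\eps$ fraction of the pairs of distinct vertices are non-edges. Split the edges into at most $2N$ classes according to the sum of their endpoints.

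Two distinct edges $\{x,y\}$ and $\{x',y'\}$ in one class are disjoint, since $x+y=x'+y'$. Suppose that $x$ is adjacent to $y'$, and put $\delta=y-y'\ne0$. Then $(x,y')\in A$, $(x,y'+\delta)\in A$ and $x+\delta=x'\in V$, contrary to \eqref{star}. Renaming the endpoints handles the other three pairs. So each class is an induced matching.

By averaging, some $n$ vertices of $V$ span at least $(1-\eps)\binom n2$ edges. The subgraph they induce is the required graph.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:book}]
We use the blow-up argument of \cite{FL}. Fix $0<\eps\le1/2$ with $(1-\eps)^3/4\ge c$, and let $n$ be large. Choose $D=2^{O(\Gamma(n,\eps))}$ so that, for all $4\le 2m\le n$, Theorem \ref{thm:rs} gives a graph on $2m$ vertices with at most $2mD$ matchings. Take $m=\lfloor\eps n/(4D)\rfloor$.

Some balanced bipartition of this graph has at least $(1-\eps)m^2$ crossing edges. Keep only these edges. The resulting bipartite graph splits into at most $\eps n/2$ nonempty induced matchings.

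Replace each vertex by $b=\lfloor(1-\eps/2)n/(2m)\rfloor$ copies, and each edge by a complete bipartite graph between the copies of its endpoints. For each matching, add a new vertex adjacent to all copies of its vertices. Add isolated vertices to reach a total of $n$. Since $2mb\ge(1-\eps)n$, the number of edges is at least
\[
(1-\eps)m^2b^2\ge(1-\eps)^3n^2/4\ge cn^2 .
\]

Every triangle contains exactly one new vertex. Because the matchings are induced, an edge between two copies lies in exactly one triangle, and an edge at a new vertex lies in exactly $b$ triangles. Hence $\bk(n,c)\le b=O(D/\eps)$.
\end{proof}

\section{Discussion}

The exponent $4/5$ comes from two competing requirements. The gaps cost about $d/\kappa$ bits of density per scale, so the clusters should be large. The test needs $\kappa^4$ to be smaller than $d$, so they cannot be too large. This allows about $d^{1/4}$ scales, each of which accounts for $d$ bits of the input, and so $\log N\approx d^{5/4}$. We see no reason why this balance should be optimal.

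\begin{conjecture}
For fixed $\eps$, Theorem \ref{thm:corner} holds with $|V|\ge N\cdot2^{-(\log N)^{1/2+o(1)}}$.
\end{conjecture}

By the arguments above, this would give the following.

\begin{conjecture}
For every fixed $c<1/4$, we have $\bk(n,c)\le2^{(\log n)^{1/2+o(1)}}$.
\end{conjecture}

Lower bounds for general graphs are far behind. The bound \eqref{jllos} applies only to the arithmetic problem, and for $\bk(n,c)$ the removal lemma of Fox \cite{Fox} gives only $2^{\Omega(\log^*n)}$.

\paragraph{Remark}
This paper does not settle the conjecture of \cite{LS} that exactly-$N$ has complexity $o(\sqrt{\log N})$, and it does not improve the known protocols for that problem. Our set $A$ is nearly all of $V\times V$, but as a subset of $[N]\times[N]$ it is sparser than Behrend's. Any exponent below $1/2$ in Theorem \ref{thm:corner} would prove that conjecture.

\end{document}
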